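\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{answer}{Answer}
\newcommand{\dR}{\mathbb R}
\newcommand{\dE}{\mathbb E}
\newcommand{\dP}{\mathbb P}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\bfm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\TAP}{\mathrm{TAP}}
\newcommand{\eq}{\mathrm{eq}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
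\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[The supersymmetric complexity below equilibrium]{The supersymmetric complexity of Ising spin glasses\\ below equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the metastable states of the Ising mixed even $p$-spin model at levels where they are exponentially numerous. States are resolved at a fixed overlap $\rho$. We prove that their annealed complexity is the Legendre transform of a Parisi value with pinned bottom atom, whenever $\rho$ is not a contact point of the minimizer. The quenched complexity is bounded by the Legendre transform in the cumulative mass at $\rho$. When $\rho$ lies in a nondegenerate gap of the Parisi measure, this bound is attained on an interval of levels below equilibrium. Replica symmetry may be broken in any way, both inside the states and among them. For models without a two-spin term we obtain the exact, positive, quenched complexity just below equilibrium at every temperature of the spin-glass phase. These results establish Monasson's formula in the stated ranges, and produce at least as many local maxima of the generalized TAP free energy, separated by extensive barriers.
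\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

The mean-field theory of glasses rests on the existence of exponentially many metastable states. It also predicts their growth rate, the complexity: one holds a mass of the Parisi measure fixed, optimizes the rest, and takes a Legendre transform in that mass \cite{Monasson}. This paper proves formulas of this kind for Ising spins.

Let $\Sigma_N=\{-1,1\}^N$, $R(x,y)=\langle x,y\rangle/N$ and $q_x=R(x,x)$. The Hamiltonian $H_N$ is the centered Gaussian field on $[-1,1]^N$ with covariance $N\xi(R(x,y))$. Throughout,
\[
\xi(x)=\sum_{p\ge2}\beta_p^2x^p\quad\text{is a nonzero even polynomial.}
\]
For $A\subset\Sigma_N$, put $Z_N(A)=2^{-N}\sum_{\sigma\in A}e^{H_N(\sigma)}$. For $\zeta\in\mc P([0,1])$ write $\zeta(s)=\zeta([0,s])$, and define
\begin{gather*}
\partial_s\Phi_\zeta+\tfrac12\xi''(s)\bigl[\partial_{xx}\Phi_\zeta+\zeta(s)(\partial_x\Phi_\zeta)^2\bigr]=0,
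\qquad \Phi_\zeta(1,x)=\log\cosh x,\\
a_\zeta(r)=\frac12\int_r^1s\xi''(s)\zeta(s)\,\dd s,\qquad P_\zeta=\Phi_\zeta(0,0)-a_\zeta(0).
\end{gather*}
By the Parisi formula \cite{TalParisi,Panchenko}, $N^{-1}\log Z_N(\Sigma_N)$ tends to $f_\eq=\min_\zeta P_\zeta$. We call the minimizer $\zeta_*$. With $\Phi_\zeta^*(s,m)=\inf_x\{\Phi_\zeta(s,x)-mx\}$, the generalized TAP free energy of Chen, Panchenko and Subag \cite{CPS} is
\[
F_\TAP=\inf_\zeta F_{\TAP,\zeta},\qquad
F_{\TAP,\zeta}(\bfm)=H_N(\bfm)+\sum_{i=1}^N\Phi^*_\zeta(q_\bfm,m_i)-Na_\zeta(q_\bfm).
\]

Fix a resolution $\rho\in(0,1)$. The weight of the state containing $\sigma$ is
\[
Z_\rho(\sigma)=Z_N(\{\tau:R(\sigma,\tau)\ge\rho\}),
\]
and the number of states at level $f$ is
\begin{equation}\label{eq:count}
\mathsf N_\ve(f)=\sum_{\sigma\in\Sigma_N}\frac{Z_N(\{\sigma\})}{Z_\rho(\sigma)}\,
1_{\{|N^{-1}\log Z_\rho(\sigma)-f|\le\ve\}}.
\end{equation}
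If the relation $R\ge\rho$ partitions the configurations into clusters, each cluster at level $f$ contributes exactly one to this sum. The definition does not presuppose such a partition.

\subsection{Controversies}

Physicists have computed the complexity in two ways. Bray and Moore \cite{BM} counted all solutions of the TAP equations. The supersymmetric saddle point of that count \cite{CGPM} instead reproduces Monasson's Legendre transform. The two answers differ in general, and the difference is attributed to marginally stable solutions \cite{ABM,CLR}.

Boursier \cite{B1} conjectured Legendre formulas for the annealed and quenched numbers of TAP states, in the bottom atom and in a cumulative mass respectively. She corrected these conjectures in \cite{B2}. There she gave spherical counterexamples for the unsigned count. She also showed that the bottom-atom formula is the large-deviation exponent for the existence of a TAP state at a level $f>f_\eq$. That exponent is never positive.

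\begin{question}
Do the Legendre formulas count anything in a typical sample?
\end{question}

\begin{answer}
Yes. In the ranges described below they give the growth rate of \eqref{eq:count}. The mass must be pinned by an equality, and the minimizer must have a gap at $\rho$. The gap expresses that the states are surrounded by extensive barriers.
\end{answer}

\subsection{Main results}

The Auffinger--Chen process of $\zeta$ starts at $X_0=0$ and solves $\dd X_s=\zeta(s)\xi''(s)M_s\,\dd s+\sqrt{\xi''(s)}\,\dd W_s$, where $M_s=\partial_x\Phi_\zeta(s,X_s)$. Set
\[
\Gamma(s)=\dE M_s^2,\qquad \Omega(r)=\frac12\int_r^1\xi''(s)(\Gamma(s)-s)\,\dd s .
\]
The function $\Omega$ is the obstacle of $\zeta$. The contact points of $\zeta_*$ are the minimizers of its obstacle. They include $\supp\zeta_*$.

\begin{definition}[Pinned problems]
For $\theta\in(0,1)$, let $\zeta_\theta$ be the unique minimizer of $P_\zeta$ among the measures
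\[
\zeta=\theta\zeta_-+(1-\theta)\zeta_+,\qquad \zeta_-\in\mc P(K),\quad\zeta_+\in\mc P([\rho,1]).
\]
Here $K=\{0\}$ in the annealed problem and $K=[0,\rho]$ in the quenched problem. Let $\Omega_-$ and $\Omega_+$ be the minima of the obstacle of $\zeta_\theta$ on $K$ and on $[\rho,1]$. We call $\theta$ gapped if neither minimum is attained at $\rho$. We set
\[
f_\theta=P_{\zeta_\theta}-\theta(\Omega_+-\Omega_-),\qquad \Sigma_\theta=\theta^2(\Omega_+-\Omega_-).
\]
\end{definition}

With $\Lambda(\theta)=\theta P_{\zeta_\theta}$, the envelope theorem turns these definitions into the Legendre relations
\[
f_\theta=\Lambda'(\theta),\qquad \Sigma_\theta=\Lambda(\theta)-\theta f_\theta .
\]
An event is \emph{exponentially likely} if it fails with probability at most $e^{-cN}$, for some $c>0$ and all large $N$.

\begin{theorem}[Annealed complexity]\label{thm:ann}
If $\theta$ is gapped for the annealed problem, then
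\[
\lim_{\ve\downarrow0}\liminf_{N\to\infty}\frac1N\log\dE\mathsf N_\ve(f_\theta)
=\lim_{\ve\downarrow0}\limsup_{N\to\infty}\frac1N\log\dE\mathsf N_\ve(f_\theta)=\Sigma_\theta .
\]
\end{theorem}

\begin{theorem}[Quenched complexity]\label{thm:que}
Consider the quenched problem and the inequalities
\begin{equation}\label{eq:main}
e^{N(\Sigma_\theta-2\ve)}\le\mathsf N_\ve(f_\theta)\le e^{N(\Sigma_\theta+2\ve)} .
\end{equation}
\begin{enumerate}
\item If $\theta$ is gapped, the upper bound is exponentially likely for every $\ve>0$.
\item Suppose that $\theta_*=\zeta_*(\rho)\in(0,1)$, and that the first contact point $q_*$ of $\zeta_*$ in $[\rho,1]$ satisfies $q_*>\rho$ and $q_*\in\supp\zeta_*$. Then there is $\theta_0<\theta_*$ with the following properties. Every $\theta\in(\theta_0,\theta_*)$ is gapped and has $\Sigma_\theta>0$, and both bounds are exponentially likely for every $\ve>0$. The corresponding levels $f_\theta$ cover an interval $(f_0,f_\eq)$.
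\end{enumerate}
\end{theorem}

The next result is not restricted to levels near $f_\eq$. Put $\tau(r)=\sum_{p:\beta_p\ne0}|r|^{p-1}$.

\begin{theorem}[Typicality of the annealed count]\label{thm:typ}
Assume that $\tau(\rho)<1$ and that
\begin{equation}\label{eq:cond}
\xi(r)-\tfrac12\log(1-\tau(r)^2)\le\tfrac12r^2\qquad\text{for }0\le r\le\rho .
\end{equation}
If $\theta$ is gapped for the annealed problem and $\Sigma_\theta\ge0$, then \eqref{eq:main} is exponentially likely for every $\ve>0$.
\end{theorem}

For $\xi(x)=\beta^2x^p$, condition \eqref{eq:cond} holds at any fixed $\beta$ and $\rho$ once $p$ is large. If $\xi''(0)=0$, it holds for all small $\rho$. This leads to a statement with no hypothesis on the shape of the Parisi measure.

\begin{corollary}\label{cor:pure}
Assume that $\xi''(0)=0$ and $\zeta_*\ne\delta_0$. For every small $\rho$ the two pinned problems coincide, and there is $f_0<f_\eq$ with the following property. Every $f\in(f_0,f_\eq)$ equals $f_\theta$ for a gapped $\theta$ with $\Sigma_\theta>0$, and \eqref{eq:main} is exponentially likely for every $\ve>0$.
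\end{corollary}

This covers the pure even $p$-spin models with $p\ge4$ at every positive temperature below the critical one, including the Gardner phase. The states are also visible in the TAP landscape.

\begin{corollary}[TAP maxima]\label{cor:tap}
Let $\theta$ be as in Theorem~\ref{thm:que}(2) or Theorem~\ref{thm:typ}. There is $c>0$ such that the following is exponentially likely for every $\ve>0$. The set $\{F_\TAP\ge N(f_\theta-c)\}$ has at least $e^{N(\Sigma_\theta-\ve)}$ connected components on which the maximum of $F_\TAP$ is within $\ve N$ of $Nf_\theta$.
\end{corollary}

\begin{remark}
If $\zeta_\theta=\theta\delta_0+(1-\theta)\delta_q$ and $Z$ is standard Gaussian, then
\[
\Lambda(\theta)=\log\dE\cosh^\theta\bigl(\sqrt{\xi'(q)}Z\bigr)+\frac\theta2\bigl[\xi(1)-\xi(q)-(1-q)\xi'(q)\bigr]-\frac{\theta^2}2\bigl[q\xi'(q)-\xi(q)\bigr].
\]
This is the familiar one-step expression. The theorems assume neither finitely many steps nor a strict Plefka inequality.
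\end{remark}

\begin{remark}
We do not prove the lower bound in \eqref{eq:main} for every gapped $\theta$ of the quenched problem with $\Sigma_\theta\ge0$. We also do not count all critical points of $F_\TAP$, so the Bray--Moore formula is not addressed.
\end{remark}

\subsection{Some literature}

For the Ising $p$-spin model, the predictions go back to Rieger \cite{Rieger} and Monasson \cite{Monasson}. States with internal replica symmetry breaking are discussed in \cite{MR,CLR}. Kent-Dobias and Kurchan \cite{KK} predicted the quenched complexity of spherical models with replica symmetry breaking among the states.

For pure spherical models, the annealed complexity of critical points was computed in \cite{ABC}, and Subag \cite{Subag} showed that it is typical at low energies. For Ising spins, Kac--Rice computations for TAP functionals appear in \cite{FMM,BCG,B1}; see also \cite{MW}. The closest work is \cite{B2}, whose strict Plefka hypothesis was removed by Pei \cite{Pei}. Both papers concern upper deviations of the free energy. We know of no earlier exact formula for a positive quenched complexity of an Ising $p$-spin model at positive temperature.

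Several ideas below are borrowed. The Slepian comparison with cavity and Onsager fields indexed by the self-overlap is that of \cite{B2}. Talagrand \cite{TalLD} studied Guerra's scheme for negative exponents. The potential $\mc F$ of Section~\ref{sec:upper} is a version of the Franz--Parisi potential \cite{FP}, and the exclusion of competitors follows \cite{HS,B2}. Lemma~\ref{lem:sep} adapts Talagrand's two-replica bound \cite{TalParisi}. Evaluating a maximum by a Kac--Rice bound in a topologically trivial regime is in the spirit of \cite{Fyodorov,HS2}. Log-concavity of the disorder given a spin is also exploited in \cite{AL}. The main new ingredients are Proposition~\ref{prop:key} and the comparison for counts in Lemma~\ref{lem:comp}.

\subsection{Organization of the paper}

Section~\ref{sec:upper} attaches TAP ancestors to every spin and deduces the upper bounds from one exponential inequality. In Section~\ref{sec:ann}, a Slepian comparison shows that this inequality is tight and describes the associated tilted law. Section~\ref{sec:que} transfers the lower bound to typical disorder. Appendix~\ref{app:facts} lists the results we quote. Appendix~\ref{app:kr} proves the exponential inequality.

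\subsection{Notation}

We write $\one=(1,\dots,1)$ and $\vartheta(s)=s\xi'(s)-\xi(s)$. The coordinatewise product is $\odot$, and a bar denotes an average over the $N$ sites. The law of $H_N$ is invariant under signed permutations of the coordinates. Constants $c,C$ do not depend on $N$.

Once a gapped $\theta$ is fixed, we abbreviate
\[
\zeta=\zeta_\theta,\quad P=P_\zeta,\quad f=f_\theta,\quad\Sigma=\Sigma_\theta,\quad q=\min\supp\zeta_+,\quad F=F_{\TAP,\zeta},\quad D=F-H_N,
\]
and we drop $\zeta$ from $\Phi_\zeta$ and $a_\zeta$. Note that $q>\rho$ and $\Sigma=\theta(P-f)$.

\section{Complexity upper bound}\label{sec:upper}

\subsection{Preliminaries on pinned minimizers}

Fix a gapped $\theta$ for either problem, and define
\[
\mc F(r)=P+\frac12\int_0^r\zeta(s)\xi''(s)(\Gamma(s)-s)\,\dd s,\qquad y(r)=\int_0^r\zeta(s)s\xi''(s)\,\dd s .
\]
By Fact~\ref{f:parisi},
\begin{equation}\label{eq:Fy}
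\dE\Phi(r,X_r)-a(r)=\mc F(r)+y(r).
\end{equation}

\begin{lemma}\label{lem:pin}
We have $1\notin\supp\zeta$, and every $s\in\supp\zeta\setminus\{0\}$ satisfies
\begin{equation}\label{eq:contact}
\Gamma(s)=s,\qquad\xi''(s)\,\dE\bigl[\partial_{xx}\Phi(s,X_s)^2\bigr]\le1 .
\end{equation}
On $[\rho,1]$ we have $\mc F(r)=f-\zeta(r)(\Omega(r)-\Omega_+)\le f$, with equality on $\supp\zeta_+$. On $K$ we have $\mc F\le P$, with equality on $\supp\zeta_-$. In particular, $\int\mc F\,\dd\zeta=f+\Sigma$.
\end{lemma}

\begin{proof}
The first-variation formula shows that $\Omega=\Omega_\pm$ on $\supp\zeta_\pm$. Since $\Gamma(1)<1$, the point $1$ does not minimize $\Omega$ on $[\rho,1]$. Since $\theta$ is gapped, every positive support point is then an interior local minimum of $\Omega$. The conditions $\Omega'=0$ and $\Omega''\ge0$ give \eqref{eq:contact}. The other claims follow from
$\mc F(r)=P-\int_{[0,r]}(\Omega(r)-\Omega(s))\,\zeta(\dd s)$.
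\end{proof}

\begin{lemma}\label{lem:near}
Consider the quenched problem. Suppose that $\theta_*=\zeta_*(\rho)\in(0,1)$ and that $\rho$ is not a contact point of $\zeta_*$. Then every $\theta<\theta_*$ close to $\theta_*$ is gapped, with $\Sigma_\theta>0$ and $f_\theta<f_\eq$. The map $\theta\mapsto(\zeta_\theta,f_\theta,\Sigma_\theta)$ is continuous and equals $(\zeta_*,f_\eq,0)$ at $\theta_*$.
\end{lemma}

\begin{proof}
Compactness and uniqueness make $\zeta_\theta$ continuous in $\theta$, and $\zeta_{\theta_*}=\zeta_*$. The obstacle is then continuous in $\theta$ for the uniform norm. This proves all but the two strict inequalities. For those, convexity gives
\[
0>f_\eq-P\ge\int\Omega\,\dd(\zeta_*-\zeta)\ge-(\theta_*-\theta)(\Omega_+-\Omega_-).
\]
Hence $\Omega_+>\Omega_-$. Moreover $f_\theta\le f_\eq+(\theta_*-2\theta)(\Omega_+-\Omega_-)$, which is less than $f_\eq$ when $\theta>\theta_*/2$.
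\end{proof}

\subsection{The ancestors of a spin}

Let $X^+$ be the process $X$ weighted by the density $1+\tanh X_1$. By Girsanov's theorem and It\^o's formula, its law has density
\begin{equation}\label{eq:psi}
\psi(B)=\exp\Bigl\{B_1-\int\Phi(s,B_s)\,\zeta(\dd s)\Bigr\}
\end{equation}
with respect to that of the centered Gaussian process $B$ with covariance $\xi'(s\wedge s')$. Put $M_s^+=\partial_x\Phi(s,X_s^+)$ for $s<1$ and $M_1^+=1$, and let $\mu_s$ be the law of $M_s^+$. Even functionals of $X$ and of $X^+$ have the same law. The martingale property and \eqref{eq:contact} give
\begin{equation}\label{eq:gram}
\dE M_s^+M_{s'}^+=s\wedge s'\qquad\text{for }s,s'\in\supp\zeta\cup\{1\}.
\end{equation}

Choose probability measures $\zeta_N\to\zeta$ with finitely many atoms, all in $\supp\zeta$, such that $\zeta_N(\rho)=\theta$ and $q$ is an atom. For each atom $s$, choose $\bfm^s\in[-1,1]^N$ with
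\[
q_{\bfm^s}=R(\bfm^s,\one)=s
\]
and with empirical law at $W_2$-distance $o(1)$ from $\mu_s$. For fixed $s>0$, one takes quantiles of $\mu_s$ and corrects two moments by a small affine change of the coordinates lying in $[-\frac12,\frac12]$. We let the number of atoms grow so slowly that the error is uniform in $s$. Define
\[
\Psi_s(\sigma)=\max_\pi F(\sigma\odot\pi\bfm^s),\qquad \mc W(\sigma)=\int\Psi_s(\sigma)\,\zeta_N(\dd s),
\]
where $\pi$ ranges over permutations of the coordinates. A maximizer plays the role of the ancestor of $\sigma$ at self-overlap $s$. We write $\bfm(\sigma)$ for the one at $s=q$.

\begin{proposition}\label{prop:key}
We have
\begin{equation}\label{eq:key}
\dE e^{H_N(\one)-\mc W(\one)}\le e^{o(N)} .
\end{equation}
If $\sigma=\sigma_N$ satisfies $R(\sigma,\one)\to r$ with $\tau(r)<1$, then
\begin{equation}\label{eq:key2}
\limsup_{N\to\infty}\frac1N\log\dE e^{H_N(\one)-\mc W(\one)+H_N(\sigma)-\mc W(\sigma)}\le\xi(r)-\tfrac12\log(1-\tau(r)^2).
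\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:kr}. Inequality \eqref{eq:key} is a lower-deviation estimate for the maxima $\Psi_s$: it is costly for a spin of high energy to have only low ancestors.

\subsection{Proof of the upper bounds}

\begin{lemma}\label{lem:cps}
Fix $\ve,L>0$. For large $N$, with probability at least $1-e^{-LN}$, all $\bfm\in[-1,1]^N$ and $\sigma\in\Sigma_N$ satisfy
\begin{equation}\label{eq:cps}
F_\TAP(\bfm)\le\log Z_N(\{\tau:|R(\tau,\sigma)-R(\bfm,\sigma)|\le\ve\})+\ve N,
\end{equation}
and all atoms $s\ge q$ of $\zeta_N$ satisfy $\Psi_s(\sigma)\le\log Z_\rho(\sigma)+\ve N$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{f:tap}(3) with $\delta\le\ve^2/6$. Suppose that $j$ members of a tuple in the band satisfy $R(\tau-\bfm,\sigma)>\ve$. Cauchy--Schwarz applied to their average gives $\ve^2\le4/j+3\delta$, so $j\le8/\ve^2$. The same holds for the opposite sign. Thus all but $j_0=\lceil16/\ve^2\rceil$ members lie in the set $A$ of \eqref{eq:cps}, and
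\[
e^{k(F_\TAP(\bfm)-\ve N/2)}\le2^kZ_N(A)^{k-j_0}Z_N(\Sigma_N)^{j_0}.
\]
Outside an event of probability $e^{-2LN}$, both $|F_\TAP|$ and $|\log Z_N(\Sigma_N)|$ are at most $CN$. Taking $k$ large proves \eqref{eq:cps}.

By Fact~\ref{f:tap}(1), $F=F_\TAP+o(N)$ on the signed permutations of $\bfm^s$, uniformly over atoms $s\ge q$. The last claim therefore follows from \eqref{eq:cps} with a tolerance smaller than $\min\{\ve/2,q-\rho\}$.
\end{proof}

Now consider the atoms $s<\rho$. In the annealed problem the only one is $s=0$, and $\Psi_0=NP$. In the quenched problem, Fact~\ref{f:tap}(2) shows that $\max F\le N(P+\ve/2)$ is exponentially likely. With Lemma~\ref{lem:cps}, we get for all $\sigma$
\[
\mc W(\sigma)\le\theta NP+(1-\theta)\log Z_\rho(\sigma)+\ve N/2 .
\]
On this event,
\[
\mathsf N_\ve(f)\le e^{-\theta N(f-\ve)}\,2^{-N}\sum_\sigma e^{H_N(\sigma)}Z_\rho(\sigma)^{\theta-1}
\le e^{N(\Sigma+3\ve/2)}\,2^{-N}\sum_\sigma e^{H_N(\sigma)-\mc W(\sigma)} .
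\]
Theorem~\ref{thm:que}(1) follows from \eqref{eq:key} and Markov's inequality. In the annealed problem the exceptional event has probability at most $e^{-LN}$ with $L$ arbitrary, and $\mathsf N_\ve\le2^N$. This proves the upper bounds in Theorems~\ref{thm:ann} and~\ref{thm:typ}.

\section{Annealed lower bound}\label{sec:ann}

Let $\dQ$ be the law of the disorder with density proportional to $e^{H_N(\one)-\mc W(\one)}$. We show that under $\dQ$ the spin $\one$ lies in a state at level $f$.

\subsection{The comparison}

Consider a rooted tree whose points have heights in $[0,1]$. It has a distinguished branch, the spine, which we identify with $[0,1]$. Write $\alpha\wedge\alpha'$ for the height of the last common ancestor of $\alpha$ and $\alpha'$. Let $B(\alpha)\in\dR^N$ and $Y(\alpha)\in\dR$ be centered Gaussian fields, independent of each other and of $H_N$, with covariances $\xi'(\alpha\wedge\alpha')I_N$ and $N\vartheta(\alpha\wedge\alpha')$.

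A marked point is a pair $(\bfm,\alpha)$ with $\alpha$ at height $q_\bfm$. Set
\[
H_t(\bfm,\alpha)=\sqrt t\,\bigl(H_N(\bfm)+Y(\alpha)\bigr)+\sqrt{1-t}\,\langle B(\alpha),\bfm\rangle .
\]
For two marked points with overlap $R$ and with $Q=\alpha\wedge\alpha'$, the $t$-derivative of the covariance is
\begin{equation}\label{eq:breg}
N\bigl[\xi(R)-\xi(Q)-\xi'(Q)(R-Q)\bigr]\ge0 .
\end{equation}
It vanishes when $R=Q$. In particular, the variances are constant. We call $(\bfm,\alpha)$ \emph{aligned} if $\alpha$ leaves the spine at height $R(\bfm,\one)$. Its covariance with $H_t(\one,1)$ is then constant too. Put
\[
\mc W_t=\int\max_\pi\bigl[H_t(\pi\bfm^s,s)+D(\bfm^s)\bigr]\zeta_N(\dd s),\qquad
J_t[\phi]=\dE\bigl[e^{H_t(\one,1)-\mc W_t}\phi\bigr],
\]
and let $\dQ_t$ be the probability measure $J_t[\,\cdot\,]/J_t[1]$.

Suppose that
\begin{equation}\label{eq:test}
\phi_t=\frac1{1+S_t},\qquad S_t=\sum_ic_i\,e^{\beta H_t(\bfm_i,\alpha_i)},
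\end{equation}
where the points are aligned, $\beta>0$, and the $c_i\ge0$ are independent of the Gaussian fields. Then
\begin{equation}\label{eq:mono}
t\longmapsto J_t[\phi_t]\quad\text{is nondecreasing.}
\end{equation}
To see this, replace each maximum by a log-sum-exp. Both $e^{-\mc W_t}$ and $\phi_t$ are then nonnegative nonincreasing functions of the Gaussian values, with nonnegative mixed second derivatives in distinct values. So is their product. In the Gaussian interpolation formula, the diagonal terms and the terms involving $H_t(\one,1)$ vanish. All other terms are nonnegative by \eqref{eq:breg}.

We next examine the endpoints. Let $w=\delta_1-\zeta$ and
\begin{equation}\label{eq:b}
b=\int a\,\dd\zeta=\frac12\int_0^1s\xi''(s)\zeta(s)^2\,\dd s=\frac12\iint\vartheta(s\wedge s')\,w(\dd s)\,w(\dd s').
\end{equation}
At $t=1$ the weight factorizes, and $J_1[1]=e^{Nb+o(N)}\dE e^{H_N(\one)-\mc W(\one)}$. Under $\dQ_1$, the Hamiltonian has law $\dQ$. It is independent of $Y(r)$, which is Gaussian with mean $Ny(r)+o(N)$ and variance $O(N)$.

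At $t=0$, the inequality $mx+\Phi^*(s,m)\le\Phi(s,x)$ gives
\begin{equation}\label{eq:fenchel}
H_0(\one,1)-\mc W_0\ge\sum_{i=1}^N\Bigl[B^i(1)-\int\Phi(s,B^i(s))\,\zeta_N(\dd s)\Bigr]+Nb-o(N).
\end{equation}
Let $\dP^+$ have density $\prod_i\psi(B^i)$, so that the coordinates of $B$ along the spine become independent copies of $X^+$. Since $\zeta_N\to\zeta$, \eqref{eq:fenchel} shows that
\begin{equation}\label{eq:start}
J_0[1_{\mc A}]\ge e^{Nb-o(N)}\qquad\text{whenever }\dP^+(\mc A)\ge\tfrac12 .
\end{equation}
Combining \eqref{eq:key}, \eqref{eq:mono} and \eqref{eq:start}, we obtain, uniformly in $t$,
\begin{equation}\label{eq:tight}
J_t[1]=e^{Nb+o(N)},\qquad\dE e^{H_N(\one)-\mc W(\one)}=e^{o(N)} .
\end{equation}
For $S_t$ as in \eqref{eq:test} and any $\ve>0$, it follows that
\begin{equation}\label{eq:transfer}
\dP^+(S_0\le1)\ge\tfrac12\quad\Longrightarrow\quad\dQ_t(S_t\le e^{\ve N})\ge e^{-o(N)} .
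\end{equation}

The function $\mc W_t$ is convex in the Gaussian variables, so $\dQ_t$ satisfies Gaussian concentration by Fact~\ref{f:gauss}. Hence a bound on a $C\sqrt N$-Lipschitz quantity that holds with probability $e^{-o(N)}$ becomes exponentially likely after an arbitrarily small loss $\ve N$. Also, the density of $\dQ_t$ has second moment at most $e^{CN}$. Events whose $\dP$-probability is at least $1-e^{-LN}$, with $L$ large, are thus exponentially likely under $\dQ_t$.

\subsection{The Franz--Parisi bound}

We use the following cascades. Given $\ve>0$, choose a nondecreasing step function $\zeta'$ with values in $(0,1)$, equal to $\theta$ on $[\rho,q)$. We take it so close to $\zeta(\cdot)$ in $L^1$ that $\Phi$ and $a$ change by at most $\ve/10$. A \emph{cascade on $[r,h]$} is a copy of the tree of Fact~\ref{f:rpc}, attached to the spine at height $r$. Its leaves $\alpha$ have height $h$ and labels $\ell_\alpha$.

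\begin{lemma}\label{lem:fp}
For every $\ve>0$, the following are exponentially likely under $\dQ$ for $\sigma=\one$:
\begin{align}
&\log Z_N(\{\tau:R(\tau,\sigma)=r\})\le N(\mc F(r)+\ve)\quad\text{for all }r\ge\rho,\label{eq:G1}\\
&|\mc W(\sigma)-N(f+\Sigma)|\le\ve N,\qquad\Psi_q(\sigma)\ge N(f-\ve).\label{eq:G2}
\end{align}
\end{lemma}

\begin{proof}
It suffices to prove each bound with $C\ve$ in place of $\ve$.

\emph{Step 1 (upper bounds).} Fix $r$ and attach a cascade on $[r,1]$. Take
\[
S_t=2^{-N}\sum_{\tau:R(\tau,\one)=r}\ \sum_\alpha\exp\bigl\{H_t(\tau,\alpha)+\ell_\alpha-N(\mc F(r)+y(r)+a(r)+\ve)\bigr\}.
\]
At $t=0$, drop the constraint on $\tau$. The sum over $\tau$ produces $\prod_i\cosh B^i(\alpha)$. Fact~\ref{f:rpc}, the law of large numbers and \eqref{eq:Fy} give $\dP^+(S_0\le1)\to1$. At $t=1$, Fact~\ref{f:rpc} shows that
\[
\log\sum_\alpha e^{\ell_\alpha+Y(\alpha)}\ge N(y(r)+a(r)-\ve)
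\]
is exponentially likely. Now \eqref{eq:transfer} and concentration give \eqref{eq:G1} for this $r$. The estimates are uniform over the at most $N+1$ values of $r$.

For an atom $s$ of $\zeta_N$, repeat the argument without a cascade, using
\[
S_t=\sum_\pi\exp\bigl\{N\bigl[H_t(\pi\bfm^s,s)+D(\bfm^s)-N(\mc F(s)+y(s)+\ve)\bigr]\bigr\}.
\]
It shows that it is exponentially likely that
\begin{equation}\label{eq:Psiup}
\Psi_s(\one)\le N(\mc F(s)+C\ve)\quad\text{for all atoms }s.
\end{equation}
By Lemma~\ref{lem:pin}, this gives the upper bound on $\mc W(\one)$.

\emph{Step 2 (lower bounds).} For $\lambda\in(0,1)$, the monotonicity of $J_t[1]$ persists when $\mc W_t$ is replaced by $(1-\lambda)\mc W_t$. At $t=1$, the field $Y$ then contributes the exponent $b+\lambda\int y\,\dd\zeta+O(\lambda^2)$. At $t=0$, Fenchel's inequality, Jensen's inequality under $\dP^+$ and \eqref{eq:Fy} give an exponent at least $b+\lambda\int(\mc F+y)\,\dd\zeta$. By \eqref{eq:tight},
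\[
\log\dE_\dQ e^{\lambda\mc W(\one)}\ge N\bigl[\lambda(f+\Sigma)-C\lambda^2-o(1)\bigr].
\]
Concentration bounds the left side by $\lambda\dE_\dQ\mc W(\one)+C\lambda^2N$. Letting $\lambda\downarrow0$ and using concentration again gives the lower bound on $\mc W(\one)$.

Every neighborhood of $q$ has $\zeta_N$-mass bounded below. By the last bound and \eqref{eq:Psiup}, applied with a smaller tolerance, it contains an atom $s$ with $\Psi_s(\one)\ge N(f-\ve)$. The law $\mu_s$ is continuous in $s$. By the gradient bound of Fact~\ref{f:gauss}, $|\Psi_s(\one)-\Psi_q(\one)|\le\ve N$ if the neighborhood is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ann}}

Let $\mathsf G_\ve$ be the set of \emph{good} spins, those satisfying \eqref{eq:G1} and \eqref{eq:G2}. Put
\[
\mathsf T=2^{-N}\sum_{\sigma\in\mathsf G_\ve}e^{H_N(\sigma)-\mc W(\sigma)} .
\]
By \eqref{eq:tight}, Lemma~\ref{lem:fp} and \eqref{eq:G2},
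\begin{equation}\label{eq:T}
\dE\mathsf T=e^{o(N)},\qquad e^{-\ve N}\mathsf T\le e^{-N(f+\Sigma)}Z_N(\mathsf G_\ve)\le e^{\ve N}\mathsf T .
\end{equation}
On the event of Lemma~\ref{lem:cps}, every good spin has $|\log Z_\rho(\sigma)-Nf|\le2\ve N$. On that event, therefore,
\begin{equation}\label{eq:NG}
\mathsf N_{2\ve}(f)\ge e^{-N(f+2\ve)}Z_N(\mathsf G_\ve)\ge e^{N(\Sigma-3\ve)}\mathsf T .
\end{equation}
Its complement contributes negligibly to $\dE\mathsf T$, because $\dE\mathsf T^2\le e^{CN}$ and $L$ is arbitrary. This proves the lower bound in Theorem~\ref{thm:ann}. \qed

\section{Quenched lower bound}\label{sec:que}

\subsection{Main statement and strategy}

\begin{proposition}\label{prop:low}
Let $\theta$ be as in Theorem~\ref{thm:que}(2) or Theorem~\ref{thm:typ}. For every $\ve>0$, the inequality $Z_N(\mathsf G_\ve)\ge e^{N(f+\Sigma-\ve)}$ is exponentially likely.
\end{proposition}

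By \eqref{eq:NG} and Lemma~\ref{lem:near}, this completes the proofs of both theorems. It suffices to find a constant $C$ such that, for all small $\ve$ and large $N$,
\begin{equation}\label{eq:goal}
\dP(\mathsf T\ge e^{-C\ve N})\ge e^{-C\ve N}.
\end{equation}
Indeed, by Gaussian concentration, it is then exponentially likely that the disorder is within distance $C'\sqrt{\ve N}$ of this event. Such a displacement changes $H_N$ by $O(\sqrt\ve N)$ uniformly on the cube. It changes the quantities in \eqref{eq:G1} and \eqref{eq:G2} by at most as much. The proposition then follows from \eqref{eq:T}.

Under \eqref{eq:cond}, we prove \eqref{eq:goal} by a second moment. For Theorem~\ref{thm:que}(2), we show instead that under $\dQ$ there are at most $e^{N(\Sigma+C\ve)}$ competing states. We will use the following observation.

\begin{lemma}\label{lem:cell}
Let $r_1>\sqrt{\rho q}$ and $q_\bfm=q$. The set $A=\{\sigma\in\mathsf G_\ve:R(\sigma,\bfm)\ge r_1\}$ satisfies $Z_N(A)\le e^{N(f+2\ve)}$ for large $N$.
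\end{lemma}

\begin{proof}
Sample $\sigma,\sigma'$ independently from the Gibbs measure restricted to $A$. By Cauchy--Schwarz, their mean overlap is at least $r_1^2/q$. Thus $R(\sigma,\sigma')\ge\rho$ with probability at least $r_1^2/q-\rho$. This probability is at most $\max_{\sigma\in A}Z_\rho(\sigma)/Z_N(A)$. Now use \eqref{eq:G1}.
\end{proof}

\subsection{The second moment}

Assume the hypotheses of Theorem~\ref{thm:typ}. Since $H_N$ is even, the good spins $\sigma'$ with $|R(\sigma,\sigma')|\ge\rho$ for a given good $\sigma$ contribute at most $e^{N(3\ve-\Sigma)}\le e^{3\ve N}$ to $\mathsf T$. The proportion of pairs with overlap $r$ is at most $e^{-Nr^2/2}$. By \eqref{eq:key2} and \eqref{eq:cond}, the pairs with $|r|<\rho$ contribute at most $e^{o(N)}$ to $\dE\mathsf T^2$. Hence $\dE\mathsf T^2\le e^{4\ve N}$, and the Paley--Zygmund inequality gives \eqref{eq:goal}. This proves Theorem~\ref{thm:typ}.

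\begin{proof}[Proof of Corollary~\ref{cor:pure}]
For every $\zeta$ we have $\Gamma\le\xi'$. Take $\rho$ so small that \eqref{eq:cond} holds and $\xi'(s)<s$ on $(0,\rho]$. Every obstacle is then strictly increasing on $[0,\rho]$. Thus $\zeta_-=\delta_0$ in the quenched problem, and the two problems coincide. Also, $\zeta_*$ has no contact point in $(0,\rho]$. Since $0\in\supp\zeta_*$ and $\zeta_*\neq\delta_0$, we get $\zeta_*(\rho)=\zeta_*(\{0\})\in(0,1)$. Apply Lemma~\ref{lem:near} and Theorem~\ref{thm:typ}.
\end{proof}

\subsection{Separation of competitors}

We turn to Theorem~\ref{thm:que}(2). Fix $r_1\in(\sqrt{\rho q_*},q_*)$, and $\delta>0$ with $4\sqrt\delta\le q_*-r_1$. As $\theta\uparrow\theta_*$, the obstacles converge uniformly, and the hypothesis on $q_*$ gives $q\to q_*$. There is therefore $c_0>0$ such that, for $\theta$ close to $\theta_*$,
\begin{equation}\label{eq:c0}
\Omega(u)-\Omega(q)\ge c_0\qquad\text{for }u\in[q-4\delta,q-\delta].
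\end{equation}
We may also assume that $\sqrt{\rho q}<r_1\le q-3\sqrt\delta$. Since $f\le P$, Lemma~\ref{lem:pin} gives $\mc F\le P$ on $[0,1]$.

Let $I$ be the set of signed permutations of $\bfm^q$, so that $|I|\le2^NN!$. For $r\in[0,r_1]$, put
\[
I_r=\{\bfm\in I:|R(\bfm,\one)-r|\le N^{-3}\}.
\]
Attach a cascade on $[r,q]$. Its last parameter is $\theta$, and its last branching is below $q-4\delta$. For $\bfm\in I_r$ define
\[
V_t(\bfm,\alpha)=H_t(\bfm,\alpha)+D(\bfm)+\ell_\alpha-Ny',\qquad y'=y(r)+\frac12\int_r^qs\xi''(s)\zeta'(s)\,\dd s .
\]
These points are aligned only up to $N^{-3}$, which produces errors $O(N^{-5})$ in \eqref{eq:breg}. Each test function $\phi$ below has first and second derivatives of $\ell^1$-norm $O(N^2\phi)$. The monotonicity \eqref{eq:mono} thus holds up to a factor $1+o(1)$. The same remark applies to other overlaps prescribed to accuracy $N^{-3}$.

\begin{lemma}\label{lem:sep}
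There is $\kappa\in(0,\delta/8)$, independent of $\theta$ near $\theta_*$ and of small $\ve$, with the following property. Uniformly in $t$ and $r$, it is exponentially likely under $\dQ_t$ that no leaf $\alpha$ and no $\bfm,\bfm'\in I_r$ satisfy
\[
R(\bfm,\bfm')\in[q-4\delta,q-\delta],\qquad\tfrac12\bigl[V_t(\bfm,\alpha)+V_t(\bfm',\alpha)\bigr]\ge N(P-\kappa).
\]
\end{lemma}

\begin{proof}
By a union bound, we may fix $u=R(\bfm,\bfm')$ to accuracy $N^{-3}$. Let $\theta'\in[3\theta/4,\theta]$.

\emph{Step 1 (a second interpolation).} Let $\alpha_u$ be the ancestor of $\alpha$ at height $u$. For each $n\ge1$, grow two new branches from $\alpha_u$ to height $q$, with endpoints $\alpha_n$ and $\alpha_n'$. Give this pair of branches the label $\ell_{\alpha,n}$, taken from an independent Poisson process of parameter $2\theta'$. Let $B'$ be an independent copy of $B$. For $0\le t'\le t$ put
\begin{align*}
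h_{t'}(\bfm,\gamma)&=\sqrt{t'}\bigl(H_N(\bfm)+Y(\gamma)\bigr)+\bigl\langle\sqrt{t-t'}\,B'(\gamma)+\sqrt{1-t}\,B(\alpha),\bfm\bigr\rangle+D(\bfm),\\
U_{t'}&=\tfrac12\bigl[h_{t'}(\bfm,\alpha_n)+h_{t'}(\bfm',\alpha'_n)\bigr]+\sqrt t\,\bigl(Y(\alpha)-Y(\alpha_u)\bigr)+\ell_\alpha+\ell_{\alpha,n}-Ny'.
\end{align*}
On the spine, use $\sqrt{t-t'}B'+\sqrt{1-t}B$ in place of $\sqrt{1-t'}B$, which has the same law. The $t'$-derivatives of the covariances are averages of terms \eqref{eq:breg}. Since $\alpha_n\wedge\alpha'_n=u$, the variance of $U_{t'}$ and its covariance with the value at $(\one,1)$ are constant, up to the errors above. Thus \eqref{eq:transfer} applies on $[0,t]$ to $S_{t'}=\sum e^{N(U_{t'}-Nv)}$, for any $v$.

At $t'=t$, apply the marking identity to the maximum over $n$. It leaves $\frac12[V_t(\bfm,\alpha)+V_t(\bfm',\alpha)]$, plus $\frac12Nt\theta'(\vartheta(q)-\vartheta(u))$, plus independent marks whose law does not depend on $N$. At $t'=0$, the term $Y(\alpha)-Y(\alpha_u)$ produces the shift $\frac12Nt\theta(\vartheta(q)-\vartheta(u))$. The cavity fields $x,x'$ acting on $\bfm,\bfm'$ then have variance $\xi'(q)$ and covariance $\xi'(u_t)$, where
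\[
\xi'(u_t)=t\xi'(u)+(1-t)\xi'(q).
\]

Given $H_N$ and the spine, Fact~\ref{f:rpc} shows that the maximum in the lemma is distributed as $\max_\alpha\ell_\alpha$ plus a $C\sqrt N$-Lipschitz function of these Gaussian variables. It therefore concentrates exponentially under $\dQ_t$. It remains to compute the level given by the comparison.

\emph{Step 2 (large $t$).} Let $\widetilde\Phi$ solve the Parisi equation with $\zeta(s)$ replaced by $\theta'$ on $[u_t,q)$. By Fenchel's inequality, Fact~\ref{f:rpc} and \eqref{eq:Fy}, the level is at most
\[
\mc F(r)+\dE\bigl[\widetilde\Phi(r,X_r)-\Phi(r,X_r)\bigr]+\tfrac12t(\theta-\theta')(\vartheta(q)-\vartheta(u))+C\ve .
\]
The function $\Gamma$ is nondecreasing and $\int_{u_t}^q\xi''=t\int_u^q\xi''$. Hence $\int_{u_t}^q\xi''\Gamma\ge t\int_u^q\xi''\Gamma$. By Fact~\ref{f:parisi} and \eqref{eq:c0}, the level is at most
\[
P-(\theta-\theta')tc_0+C(\theta-\theta')^2+C\ve .
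\]
A suitable $\theta'$ makes this at most $P-ct^2+C\ve$.

\emph{Step 3 (small $t$).} Take $\theta'=\theta$ and put $g=\partial_x\Phi(q,\cdot)$. Since $\partial_{xx}\Phi\le1$,
\begin{equation}\label{eq:strong}
mx+\Phi^*(q,m)\le\Phi(q,x)-\tfrac12(m-g(x))^2 .
\end{equation}
The average of the two quadratic terms, at $(m,x)$ and at $(m',x')$, is at least $\frac1{16}(m-m')^2-\frac14|x-x'|$. Here $\|\bfm-\bfm'\|^2\ge2\delta N$. The difference $x_i-x_i'$ involves only the last level and has variance $O(t)$. The level is thus at most $P-\delta/8+C\sqrt t+C\ve$. Together with Step~2, this proves the lemma.
\end{proof}

\subsection{Counting competitors}

Take $\theta$ so close to $\theta_*$ that $P-f\le\kappa/2$, and let $\ve\le\kappa/20$ be small. Call a subset of $I$ \emph{separated} if its pairwise overlaps are less than $q-\delta$.

\begin{lemma}\label{lem:comp}
It is exponentially likely under $\dQ$ that every separated subset of
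\[
\{\bfm\in I:|R(\bfm,\one)|\le r_1,\ F(\bfm)\ge N(f-\ve)\}
\]
has at most $e^{N(\Sigma+C\ve)}$ elements. The constant $C$ does not depend on $\ve$.
\end{lemma}

\begin{proof}
Since $F$ is even, it suffices to treat each of polynomially many slices $I_r$. For $i=(\bfm,\alpha)$ and $j=(\bfm',\alpha')$, write $i\sim j$ if $\alpha=\alpha'$ and $R(\bfm,\bfm')\ge q-\delta$. With $C_1$ to be chosen, set
\[
e_i=e^{N[V_t(i)-N(f-4\ve)]},\qquad
\mc N_t=\sum_i\frac{e_i}{1+\sum_{j\sim i}e_j},\qquad
\phi_t=\frac1{1+e^{-N(\Sigma+C_1\ve)}\mc N_t}.
\]
Each summand of $\mc N_t$ has first and second derivatives of $\ell^1$-norm at most $CN^2$ times its value. The same is then true of $\phi_t$.

\emph{Step 1 (monotonicity).} Call $i$ high if $V_t(i)\ge N(f-5\ve)$. On the event of Lemma~\ref{lem:sep}, the relation $\sim$ is transitive on the high indices. Indeed, $i\sim j\sim k$ forces the overlap of $i$ and $k$ to be at least $q-4\delta$.

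A fractional moment bound shows that $\sum_ie^{V_t(i)}\le e^{N^{3/2}}$, except with probability $e^{-cN^{3/2}}$. Then the indices that are not high satisfy $\sum e_i\le e^{-\ve N^2/2}$. Deleting them changes $\phi_t$ and its first two derivatives by $O(N^2e^{-\ve N^2/2})$. After this deletion,
\[
\mc N_t=\sum_{\text{classes }\mc C}\frac{e_{\mc C}}{1+e_{\mc C}},\qquad e_{\mc C}=\sum_{i\in\mc C}e_i .
\]
This function is nondecreasing, and its mixed second derivatives are nonpositive. So $\phi_t$ has the signs used in the proof of \eqref{eq:mono}. On the exceptional events we use the polynomial bound on the derivatives. Integrating in $t$ and using \eqref{eq:tight},
\begin{equation}\label{eq:almost}
J_1[\phi_1]\ge\tfrac12J_0[\phi_0]-e^{N(b-c)} .
\end{equation}

\emph{Step 2 (the endpoint $t=0$).} Let
\[
\widehat V(\alpha)=\ell_\alpha+\sum_i\Phi(q,B^i(\alpha))-Na(q)-Ny'.
\]
By \eqref{eq:strong}, $V_0(\bfm,\alpha)\le\widehat V(\alpha)-\frac12\|\bfm-g(B(\alpha))\|^2$. By Fact~\ref{f:rpc} and \eqref{eq:Fy}, with $\dP^+$-probability tending to one, the family $\{\widehat V(\alpha)\}$ is dominated by a copy of $\{\ell_\alpha+N(P+\ve)\}$.

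In particular $\max\widehat V\le N(P+2\ve)$. Two high points of the same leaf are then at squared distance at most $8N(P-f+7\ve)\le2\delta N$. Each leaf thus carries at most one class. The number of leaves carrying one is at most
\[
e^{(\theta+\ve)N(P-f+6\ve)}\sum_\alpha e^{(\theta+\ve)\ell_\alpha},
\]
and the last sum is almost surely finite. Since $\theta(P-f)=\Sigma$, we have $\dP^+(\phi_0\ge\frac12)\to1$ for a suitable $C_1$. By \eqref{eq:start}, \eqref{eq:tight} and \eqref{eq:almost},
\[
\dQ_1\bigl(\mc N_1\le e^{N(\Sigma+(C_1+1)\ve)}\bigr)\ge e^{-o(N)} .
\]

\emph{Step 3 (the endpoint $t=1$).} It is exponentially likely that some leaf satisfies $\ell_\alpha+Y(\alpha)-Ny'\ge-\ve N$. In this leaf, separated points with $F\ge N(f-3\ve)$ lie in distinct classes. Each such class contributes at least $1/3$ to $\mc N_1$. With $\dQ$-probability $e^{-o(N)}$, every separated subset of $I_r\cap\{F\ge N(f-3\ve)\}$ therefore has the required size.

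By concentration, it is exponentially likely that $H_N$ is uniformly within $\ve N$ of a Hamiltonian with this property. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:que}}

It remains to prove \eqref{eq:goal}. Let $\dP^*$ be the law of $(H_N,\sigma)$ with weight proportional to $e^{H_N(\sigma)-\mc W(\sigma)}1_{\{\sigma\in\mathsf G_\ve\}}$. Its first marginal has density $\mathsf T/\dE\mathsf T$. After the sign change that maps $\sigma$ to $\one$, the Hamiltonian has law $\dQ(\,\cdot\mid\one\in\mathsf G_\ve)$.

Say that a good spin $\sigma'$ is \emph{visible} from $\sigma$ if
\[
|R(\sigma,\sigma')|\ge\rho\qquad\text{or}\qquad|R(\sigma,\bfm(\sigma'))|\le r_1 .
\]
Spins of the first kind have total $Z_N$-weight at most $2Z_\rho(\sigma)$. For the second kind, take a maximal separated subset of their ancestors. Every ancestor is within distance $\sqrt{2\delta N}$ of a member $\bfm$ of this subset. The corresponding spin then satisfies $R(\sigma',\bfm)\ge q-\sqrt{2\delta}\ge r_1$. By Lemmas~\ref{lem:cell} and~\ref{lem:comp}, it is exponentially likely under $\dP^*$ that the visible spins contribute at most $e^{C\ve N}$ to $\mathsf T$.

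Given $H_N$, let $\sigma,\sigma'$ be independent samples from the conditional law of the spin. Write $\langle\cdot\rangle$ for their average, and let $p$ be the probability that $\sigma'$ is visible from $\sigma$. Cauchy--Schwarz for second-moment matrices gives
\[
(1-p)r_1^2\le\bigl\langle R(\sigma,\bfm(\sigma'))^2\bigr\rangle
\le\bigl\langle R(\sigma,\sigma')^2\bigr\rangle^{1/2}\bigl\langle R(\bfm(\sigma),\bfm(\sigma'))^2\bigr\rangle^{1/2}\le q\sqrt{\rho^2+p}\,.
\]
Since $r_1^2>\rho q$, this forces $p\ge c>0$. With $\dP^*$-probability at least $c/2$, the visible spins therefore carry a fraction at least $c/2$ of $\mathsf T$. After enlarging $C$, we get $\dP^*(\mathsf T\le e^{C\ve N})\ge c/4$. Finally,
\[
\dP(\mathsf T\ge e^{-\ve N})\ge e^{-C\ve N}\,\dE\bigl[\mathsf T;\ e^{-\ve N}\le\mathsf T\le e^{C\ve N}\bigr]
\ge e^{-C\ve N}\Bigl(\frac c4\,\dE\mathsf T-e^{-\ve N}\Bigr).
\]
With \eqref{eq:T}, this gives \eqref{eq:goal}. \qed

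\subsection{Local maxima of the TAP free energy}

\begin{proof}[Proof of Corollary~\ref{cor:tap}]
The obstacle is analytic on $(\rho,q)$, and $\Omega(\rho)>\Omega_+$. So there is $r_1\in(\sqrt{\rho q},q)$ with $\Omega(r_1)>\Omega_+$. Put $c=(f-\mc F(r_1))/2>0$. Work on the events of Lemma~\ref{lem:cps} and Proposition~\ref{prop:low}, with $\ve$ small.

Let $\sigma$ be good. Then $F_\TAP(\bfm(\sigma))\ge N(f-2\ve)$. By \eqref{eq:cps} and \eqref{eq:G1}, we have $F_\TAP<N(f-c)$ on $\{R(\cdot,\sigma)=r_1\}$, and $F_\TAP\le N(f+3\ve)$ on $\{R(\cdot,\sigma)\ge r_1\}$. The component of $\{F_\TAP\ge N(f-c)\}$ containing $\bfm(\sigma)$ therefore lies in $\{R(\cdot,\sigma)>r_1\}$. Its maximum is within $3\ve N$ of $Nf$.

Every good $\sigma'$ with the same component satisfies $R(\sigma',\bfm(\sigma))>r_1$. By Lemma~\ref{lem:cell}, these spins have total weight at most $e^{N(f+2\ve)}$. Proposition~\ref{prop:low} then gives at least $e^{N(\Sigma-3\ve)}$ components.
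\end{proof}

\appendix

\section{The Parisi PDE and other standard facts}\label{app:facts}

\begin{fact}[Parisi calculus \cite{AC1,AC2,Chen}; see also {\cite[Appendix A]{B2}}]\label{f:parisi}
The functional $P_\zeta$ is continuous and strictly convex, and $0\in\supp\zeta_*$. The function $\Phi_\zeta$ is even and smooth in $x$, with $|\partial_x\Phi_\zeta|<1$, $0<\partial_{xx}\Phi_\zeta\le1$, and bounded higher $x$-derivatives. It is uniformly Lipschitz in $\zeta(\cdot)\in L^1$, and $\Gamma$ depends continuously on $\zeta$. The process $M$ is a martingale, and
\[
\Gamma'(s)=\xi''(s)\,\dE\bigl[\partial_{xx}\Phi_\zeta(s,X_s)^2\bigr],\qquad
\frac{\dd}{\dd s}\dE\Phi_\zeta(s,X_s)=\tfrac12\zeta(s)\xi''(s)\Gamma(s).
\]
If $\widetilde\Phi$ corresponds to the coefficient $\zeta(\cdot)+\lambda h$, with $h$ bounded, then
\[
\dE\bigl[\widetilde\Phi(r,X_r)-\Phi_\zeta(r,X_r)\bigr]=\frac\lambda2\int_r^1h\,\xi''\,\Gamma+O(\lambda^2).
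\]
In particular, the derivative of $P$ at $\zeta$ in the direction $\nu-\zeta$ is $\int\Omega\,\dd(\nu-\zeta)$.
\end{fact}

On an open interval where $\zeta(s)=\theta$, the function $U=e^{\theta\Phi}$ solves a heat equation, and $\Gamma(s)$ is a Gaussian integral of $(\partial_xU)^2/U$. Since $\log U$ is Lipschitz in $x$, a small complex change of $s$ multiplies $U$ by a factor uniformly close to one. Thus $\Gamma$ is real analytic on such an interval.

\begin{fact}[The TAP free energy]\label{f:tap}
\leavevmode
\begin{enumerate}
\item The function $\Phi_\zeta^*$ is continuous on $[0,1]\times[-1,1]$. The correction $N^{-1}(F_\TAP-H_N)(\bfm)$ is a continuous function of the empirical law of the $|m_i|$. Suppose that $\Gamma(s)=s$, and that $\Omega$ attains its minimum over $[s,1]$ at $s$ and on $\supp\zeta\cap[s,1]$. Then $\zeta$ attains the infimum defining this correction at the law of $|M_s|$. See \cite{CPS} and \cite[Appendix A.3]{B2}.
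\item For every $\zeta$, $\limsup_NN^{-1}\dE\max F_{\TAP,\zeta}\le P_\zeta$. This is proved in \cite[Section 2.1]{B2} for a dense set of $\zeta$, and extends by continuity.
\item Fix $\ve,L>0$. For small $\delta$, large $k$ and large $N$, with probability at least $1-e^{-LN}$, every $\bfm$ satisfies
\[
\sum Z_N(\{\tau^1\})\cdots Z_N(\{\tau^k\})\ge e^{k(F_\TAP(\bfm)-\ve N)}.
\]
The sum is over the band of tuples with $|R(\tau^a,\bfm)-q_\bfm|\le\delta$ and $|R(\tau^a,\tau^b)-q_\bfm|\le\delta$ for all $a\ne b$. See \cite[Theorem 1]{CPS}.
\end{enumerate}
\end{fact}

\begin{fact}[Cascades {\cite[Chapter 2]{Panchenko}, \cite[Section 2.1]{B2}}]\label{f:rpc}
A Poisson process of parameter $x>0$ has intensity $xe^{-x\ell}\dd\ell$. Adding independent copies of a variable $W$ to its points translates it, in law, by $x^{-1}\log\dE e^{xW}$. This is the marking identity.

Let $\zeta'$ take the values $x_1<\dots<x_n$ on successive subintervals of $[r,h)$. Consider the tree that branches countably at the left end of each subinterval, the $j$-th branchings carrying independent Poisson processes of parameter $x_j$. Let $\ell_\alpha$ be the sum of the points along the path to the leaf $\alpha$. Conditionally on the fields at height $r$,
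\begin{align*}
\{\ell_\alpha+Y(\alpha)\}&\overset d=\Bigl\{\ell_\alpha+Y(r)+\frac N2\int_r^hs\xi''(s)\zeta'(s)\,\dd s\Bigr\},\\
\Bigl\{\ell_\alpha+\sum_i\Phi_{\zeta'}(h,B^i(\alpha))\Bigr\}&\overset d=\Bigl\{\ell_\alpha+\sum_i\Phi_{\zeta'}(r,B^i(r))\Bigr\}.
\end{align*}
For other marks, the translation is found by iterating the marking identity. The variables $\max_\alpha\ell_\alpha$ and $\log\sum_\alpha e^{x\ell_\alpha}$, for $x>x_n$, have exponential tails.
\end{fact}

\begin{fact}[Gaussian estimates]\label{f:gauss}
A probability measure with a log-concave density with respect to a standard Gaussian law satisfies $\log\dE e^{\lambda(G-\dE G)}\le\lambda^2/2$ for every $1$-Lipschitz $G$ \cite{Ledoux}.

Let $\mathsf K$ be the largest of $N^{-1/2}\sup\|\nabla H_N\|$, $\sup\|\nabla^2H_N\|_{\mathrm{op}}$, and $\sqrt N$ times the Lipschitz constant of $\nabla^2H_N$ in operator norm, all taken on the cube. For every $L$ there is $L'$ with $\dP(\mathsf K>L')\le e^{-LN}$ \cite[Appendix C]{BSZ}.
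\end{fact}

\section{The Kac--Rice estimate and Hessian bounds}\label{app:kr}

\subsection{A determinant bound at local maxima}

The logarithm of the determinant is concave on positive matrices. We bound it by a tangent plane.

\begin{lemma}\label{lem:det}
Fix $\ve,\kappa,L>0$. For large $N$, the following holds with probability at least $1-e^{-LN}$. Let $\bfm\in[-1,1]^N$ and $v=\xi''(q_\bfm)$. Let $S$ be diagonal, with $u_i=S_{ii}^2\le L$ and $v\,\overline{u^2}\le1-\kappa$. Let $\|d\|\le L\sqrt N$, and let $\Pi\succeq0$ have trace at most $L$. If
\[
A=\diag(d)-S\,\nabla^2H_N(\bfm)\,S+\Pi\succeq0,
\]
then $\log\det A\le\sum_id_i-N-\frac N2v\,\bar u^2+\ve N$.
\end{lemma}

\begin{proof}
Work on the event $\mathsf K\le L'$. Move $S$ by $\delta$ in operator norm and $\bfm$ by $\delta\sqrt N$, and add $C\delta$ to each $d_i$. This can only increase $A$. We may therefore assume that $|S_{ii}|\ge\delta$ and that $(\bfm,S)$ belongs to a net of size $e^{CN}$. It suffices to treat one such pair with failure probability $e^{-cN^2}$.

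Put $T=S^{-2}+v\bar uI_N-\nabla^2H_N(\bfm)$. Up to a perturbation of rank two, the Hessian is a GOE matrix with entries of variance $v/N$. By the deformed semicircle law \cite{Pastur,Biane}, the diagonal entries of $(T-z)^{-1}$ are asymptotic to $(u_i^{-1}-\omega)^{-1}$, where
\[
z=\omega-v\Bigl(\overline{(u^{-1}-\omega)^{-1}}-\bar u\Bigr).
\]
At $\omega=0$, the right side vanishes and has derivative $1-v\overline{u^2}\ge\kappa$. The limiting spectrum therefore lies in $[2c_1,\infty)$ for some $c_1>0$. With $\chi(x)=1/\max\{x,c_1\}$ we get, in probability,
\[
\Bigl(\frac1N\sum_i(\chi(T)_{ii}-u_i)^2\Bigr)^{1/2}\to0,\qquad
\overline{\log u}-\frac1N\log\det\chi(T)-\frac v2\bar u^2\to0 .
\]
The second limit is the usual TAP determinant identity; see \cite{BCG} and \cite[Appendix B.2]{B2}. Both statistics are $C/N$-Lipschitz in the disorder, so they concentrate at speed $N^2$.

Set $G=S^{-1}\chi(T)S^{-1}$. Then $\log\det A\le\tr(AG)-N-\log\det G$, and
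\[
\tr(AG)=\tr\bigl(T\chi(T)\bigr)+\sum_i(d_i-1-v\bar uu_i)G_{ii}+\tr(\Pi G).
\]
The first term is at most $N$ and the last is $O(1)$. The $G_{ii}$ tend to one in mean square, and $-\log\det G=\frac N2v\bar u^2+o(N)$. The claim follows.
\end{proof}

\subsection{Lower deviations at a prescribed empirical law}

Let $X\in\dR^k$ have a smooth density $\mathsf p$ whose logarithm is a Lipschitz perturbation of a Gaussian log-density. Let $g_1,\dots,g_k:\dR\to(-1,1)$ be smooth, with $0<g_j'\le1$. Let $\lambda$ be a random sign of mean $r$, independent of $X$, and let each $\lambda_j$ be either $1$ or $\lambda$. Define
\[
m_{-1}=\lambda,\quad m_0=1,\quad m_j=\lambda_jg_j(X_j),\quad x_j=-\lambda_j\partial_j\log\mathsf p(X)\qquad(1\le j\le k).
\]
Put $Q_{jl}=\dE m_jm_l$. For $j,l\ge1$, put $\mathsf C_{jl}=\xi'(Q_{jl})$ and $\mathsf J_{jl}=\dE x_jx_l$.

Fix $\bfm_0=\one$ and $\bfm_{-1}=\sigma\in\Sigma_N$, with $R(\sigma,\one)\to r$. Let $\mc A_\ve$ be the set of tuples $(\bfm_1,\dots,\bfm_k)$ in the cube for which the joint empirical law of $(\bfm_j)_{j\ge-1}$ is within $W_2$-distance $\ve$ of the law of $(m_j)_{j\ge-1}$.

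\begin{proposition}\label{prop:kr}
Assume that $\mathsf C$ is positive definite and that $\xi''(Q_{jj})\,\dE[g_j'(X_j)^2]\le1$ for $1\le j\le k$. For all real $w_{-1},\dots,w_k$ and all $\ve>0$,
\[
\limsup_{N\to\infty}\frac1N\log\dE\inf_{\mc A_\ve}\exp\Bigl\{\sum_{j\ge-1}w_jH_N(\bfm_j)\Bigr\}\le\mc E,
\]
where
\begin{multline}\label{eq:E}
\mc E=\frac12\sum_{j,l\ge-1}w_jw_l\,\xi(Q_{jl})+\sum_{j\ge1}w_j\,\xi'(Q_{jj})\,\dE g_j'(X_j)\\
-\dE\log\mathsf p(X)-\frac12\log\det(2\pi\mathsf C)+\frac12\tr(\mathsf C\mathsf J)-k .
\end{multline}
\end{proposition}

\begin{proof}
We evaluate the exponential at the maximizer of a penalized Hamiltonian, and then sum over all its local maxima. The infimum has second moment at most $e^{CN}$, so events of probability $e^{-LN}$, with $L$ large, can be discarded.

\emph{Step 1 (reduction to a torus).} Multiply the $g_j$ by a constant slightly less than one. Multiply $\sqrt{\mathsf p}$ by a wide smooth cutoff and renormalize. This changes $\mc E$ and the law of $(m_j)$ arbitrarily little, and makes the assumed inequalities strict.

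On a box containing the support, use coordinates $z_j$ with $\dd z_j=\sqrt{g_j'}\,\dd X_j$, and write $g_j(X_j)=\mathsf m_j(z_j)$. Embed the box in a large flat torus $\mathbb T^k$. Extend $\mathsf m_j$ to a smooth periodic function with values in $[-1,1]$. Let $\mathsf p_0$ be the density of $z$. On the box,
\begin{gather}
u_j:=(\mathsf m_j')^2=g_j',\qquad
\dE\log\mathsf p=\dE\log\mathsf p_0+\tfrac12\textstyle\sum_j\dE\log u_j,\label{eq:change}\\
x_j=-\lambda_j\bigl(\mathsf m_j''+\mathsf m_j'\,\partial_j\log\mathsf p_0\bigr).\label{eq:score}
\end{gather}
Replace $\mathsf p_0$ by the positive density $\mathsf p_\kappa\propto\mathsf p_0+\kappa$, and define $x_j$ by \eqref{eq:score} with $\mathsf p_\kappa$. Since $\mathsf p_0$ is the square of a smooth function, dominated convergence shows that the entropy, $Q$, $\mathsf J$ and $\dE|\nabla\log\mathsf p_\kappa|^2$ converge as $\kappa\downarrow0$. From now on, expectations of site variables refer to $\mathsf p_\kappa$. Integration by parts gives
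\begin{equation}\label{eq:stein}
\dE x_jm_l=\delta_{jl}\,\dE u_j\qquad(j\ge1,\ l\ge-1).
\end{equation}

\emph{Step 2 (the penalty).} Let $\mc L=\Delta+\nabla\log\mathsf p_\kappa\cdot\nabla$. Its eigenfunctions are smooth and span a dense subspace of $C(\mathbb T^k)$. Enumerate as $\varphi_1,\varphi_2,\dots$ the nonconstant members of an eigenbasis and their products with $\lambda$. Each is centered, and $\mc L\varphi_l=-\nu_l\varphi_l$ with $\nu_l>0$.

A point $z=(z_{ij})\in(\mathbb T^k)^N$ defines $(\bfm_1,\dots,\bfm_k)$, where $\lambda=\sigma_i$ at site $i$. Let $\eta_{ij}$ be independent smooth stationary centered Gaussian processes on the circle, with $\Var\eta_{ij}'=1$. For $\gamma>0$, set
\[
G(z)=\sum_{j=1}^kH_N(\bfm_j)+\gamma\sum_{i,j}\eta_{ij}(z_{ij})-N\Lambda_0\sum_{l\le n}(\overline{\varphi_l})^2 .
\]
Fix a small weak neighborhood $\mc U$ of the law of $(\lambda,z)$. For large $n$, the empirical law lies in $\mc U$ whenever $\sum_{l\le n}(\overline{\varphi_l})^2$ is small enough. Outside a discarded event, the first two terms of $G$ are $O(N)$. For large $\Lambda_0$, the maximizer of $G$ thus has its empirical law in $\mc U$, and it defines a point of $\mc A_\ve$. It remains to bound
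\begin{equation}\label{eq:sum}
\dE\sum_z\exp\Bigl\{\sum_jw_jH_N(\bfm_j)\Bigr\},
\end{equation}
where the sum is over the local maxima of $G$ with empirical law in $\mc U$, outside the discarded events.

\emph{Step 3 (the determinant).} Put $V=2\Lambda_0\sum_{l\le n}\overline{\varphi_l}\,\varphi_l$ and $y_{ij}=\partial_iH_N(\bfm_j)$. Site functions in sums over $i$ are evaluated at $(\sigma_i,z_i)$. The critical point equation is
\begin{equation}\label{eq:crit}
\partial_jV=\lambda_j\mathsf m_j'\,y_{ij}+\gamma\eta_{ij}' .
\end{equation}
The $j$-th diagonal block of $-\nabla^2G$ has the form considered in Lemma~\ref{lem:det}, with
\[
S_{ii}=\lambda_j\mathsf m_j',\qquad d_{ij}=\partial_j^2V-\lambda_j\mathsf m_j''\,y_{ij}-\gamma\eta_{ij}'' .
\]
The matrix $\Pi$ comes from the penalty. The size conditions of that lemma hold outside a discarded event. Its condition on $\overline{u^2}$ holds if $\kappa$ and $\mc U$ are small.

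The choice of eigenfunctions gives
\[
\overline{\mc LV}=-2\Lambda_0\sum_{l\le n}\nu_l(\overline{\varphi_l})^2\le0 .
\]
In other words, $\sum_{i,j}\partial_j^2V\le-\sum_{i,j}\partial_j\log\mathsf p_\kappa\,\partial_jV$. Substituting \eqref{eq:crit} removes the penalty altogether:
\[
\sum_{i,j}d_{ij}\le\sum_{i,j}x_jy_{ij}-\gamma\sum_{i,j}\bigl(\eta_{ij}''+\eta_{ij}'\,\partial_j\log\mathsf p_\kappa\bigr)=:\mathsf L_0 .
\]
At a local maximum, Fischer's inequality bounds the determinant by the product of the determinants of the diagonal blocks. Hence, for any fixed $\ve'>0$, every term of \eqref{eq:sum} satisfies
\begin{equation}\label{eq:detb}
\log|\det\nabla^2G|\le\mathsf L_0-Nk-\frac N2\sum_j\xi''(Q_{jj})(\dE u_j)^2+\ve'N,
\end{equation}
provided that $\mc U$ is small.

\emph{Step 4 (Kac--Rice).} Enlarge the sum \eqref{eq:sum} to all critical points with empirical law in $\mc U$ that satisfy \eqref{eq:detb}. Since $\Cov(\nabla G)\succeq\gamma^2I$, the weighted Kac--Rice formula applies \cite[Chapter 6]{AW}. For fixed $z$, the variable $\mathsf L=\mathsf L_0+\sum_jw_jH_N(\bfm_j)$ is centered Gaussian. An exponential tilt does not change covariances, so
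\[
\dE\bigl[e^{\mathsf L}\mid\nabla G=0\bigr]\,p_{\nabla G}(0)\le e^{\frac12\Var\mathsf L}\det\bigl(2\pi\Cov(\nabla G)\bigr)^{-1/2}.
\]
Differentiate the covariance of $H_N$ and use \eqref{eq:stein}. Up to an error that vanishes as $\mc U$ shrinks,
\[
\frac{\Var\mathsf L}N=\sum_{j,l}w_jw_l\xi(Q_{jl})+2\sum_{j\ge1}w_j\xi'(Q_{jj})\dE u_j+\tr(\mathsf C\mathsf J)+\sum_{j\ge1}\xi''(Q_{jj})(\dE u_j)^2+O(\gamma^2).
\]
The term involving $\xi''$ cancels the one in \eqref{eq:detb}.

The matrix $\Cov(\nabla G)$ is block diagonal over the sites, up to a perturbation of bounded rank and norm. Its blocks are close to $\mathsf S\mathsf C\mathsf S+\gamma^2I_k$, where $\mathsf S=\diag(\lambda_j\mathsf m_j')$. Finally, $\overline{\log\mathsf p_\kappa}$ is close to its mean on $\mc U$. The domain of integration therefore has volume at most $\exp\{N(\ve'-\dE\log\mathsf p_\kappa)\}$.

Collect these terms. Let $\mc U$ shrink and $\ve'\downarrow0$, then let $\kappa\downarrow0$, and then $\gamma\downarrow0$. By \eqref{eq:change}, the resulting exponent is $\mc E$.
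\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\emph{Step 1 (discretization).} Take increasing finite sets $\{s_1,\dots,s_k\}\subset\supp\zeta\setminus\{0\}$ whose union is dense in that set. Choose weights $\zeta_j\ge0$ such that the probability measures $\zeta(0)\delta_0+\sum_j\zeta_j\delta_{s_j}$ converge to $\zeta$. Apply Proposition~\ref{prop:kr} with
\[
X_j=X^+_{s_j},\quad g_j=\partial_x\Phi(s_j,\cdot),\quad\lambda_j=1,\quad w_{-1}=0,\quad w_0=1,\quad w_j=-\zeta_j .
\]
By \eqref{eq:gram}, $\mathsf C_{jl}=\xi'(s_j\wedge s_l)$, which is positive definite. The remaining hypotheses follow from \eqref{eq:psi} and \eqref{eq:contact}.

If $(\bfm_j)\in\mc A_\ve$, some permutation of $\bfm^s$ lies within distance $\sqrt N(W_2(\mu_s,\mu_{s_j})+\ve+o(1))$ of $\bfm_j$. Hence, for large $N$,
\[
\mc W(\one)\ge\sum_j\zeta_jH_N(\bfm_j)+Nd_*-\omega(1+\mathsf K)N,\qquad d_*=\int\dE\Phi^*(s,M^+_s)\,\zeta(\dd s)-b,
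\]
where $\omega\to0$ as the discretization is refined and $\ve\downarrow0$. The event that $\mathsf K$ is large is negligible by Cauchy--Schwarz. To prove \eqref{eq:key}, it suffices to show that $\limsup\mc E\le d_*$ under refinement.

\emph{Step 2 (the cancellation).} Let $\psi_k$ be the conditional expectation of $\psi$ given $(B_{s_j})_{j\le k}$. Integration by parts shows that the second line of \eqref{eq:E} equals
\[
\tfrac12\dE\bigl[\nabla\log\psi_k(X)^{\mathsf T}\,\mathsf C\,\nabla\log\psi_k(X)\bigr]-\dE\log\psi_k(X).
\]
This is half the relative Fisher information minus the relative entropy. Conditioning decreases the Fisher information. By martingale convergence, the entropy tends to that of $(X_s^+)_{s\in\supp\zeta}$. The increment after $\max\supp\zeta$ is an independent shifted Gaussian, which contributes equally to the two terms. The upper limit of the display is therefore at most $\frac12\mc I-\dE\log\psi(X^+)$, where $\mc I$ is the Fisher information of \eqref{eq:psi}.

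Recall that $w=\delta_1-\zeta$. By \eqref{eq:gram},
\[
\mc I=\iint\xi'(s\wedge s')\,\dE[M_s^+M_{s'}^+]\,w(\dd s)w(\dd s')=\iint(s\wedge s')\,\xi'(s\wedge s')\,w(\dd s)w(\dd s').
\]
Put $\mc X=\int\xi'(s)\,\dE\partial_{xx}\Phi(s,X_s^+)\,\zeta(\dd s)$. Gaussian integration by parts against $\psi$ gives
\[
\int\dE[X_s^+M_s^+]\,w(\dd s)=\mc I-\mc X .
\]
Since $\Phi(s,X_s^+)=\Phi^*(s,M_s^+)+X_s^+M_s^+$ for $s<1$, we get $\dE\log\psi(X^+)=\mc I-\mc X-d_*-b$. The first line of \eqref{eq:E} tends to $\frac12\iint\xi(s\wedge s')\,w(\dd s)w(\dd s')-\mc X$. Adding the two lines,
\[
\limsup\mc E\le d_*+b-\frac12\iint\vartheta(s\wedge s')\,w(\dd s)w(\dd s')=d_*,
\]
by \eqref{eq:b}. This proves \eqref{eq:key}.

\emph{Step 3 (two spins).} Apply Proposition~\ref{prop:kr} to two independent copies of the vector in Step~1. Take $\lambda_j=\lambda$ on the second copy, and $w_{-1}=w_0=1$. The matrix $\mathsf J$ is block diagonal, and the overlaps between the two copies are $rs_js_l$. Keep the notation $\mc E$ and $\mathsf C$ for one copy. The new exponent is
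\[
2\mc E+\sum_p\beta_p^2r^p\Bigl(1-\sum_j\zeta_js_j^p\Bigr)^2-\frac12\log\det(I-\mathsf R^2),
\qquad\mathsf R=\mathsf C^{-1/2}\bigl(\xi'(rs_js_l)\bigr)_{j,l}\mathsf C^{-1/2}.
\]
The middle term is at most $\xi(r)$. Let $v_p=(s_j^{p-1})_j$. The kernel $x\wedge x'-xx'$ is positive semidefinite on $[0,1]$, so $\mathsf C\succeq p\beta_p^2v_pv_p^{\mathsf T}$ for each $p$. The trace norm of $\mathsf R$ is thus at most $\tau(r)<1$. This shows that the joint covariance is positive definite and that $\det(I-\mathsf R^2)\ge1-\tau(r)^2$. Steps~1 and~2 now give \eqref{eq:key2}. \qed

\begin{thebibliography}{99}
\bibitem{AL} P.~M. Aronow and P. Lopatto, \emph{Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model}, arXiv:2609.09103.
\bibitem{ABM} T. Aspelmeier, A.~J. Bray and M.~A. Moore, \emph{Complexity of Ising spin glasses}, Phys. Rev. Lett. 92 (2004).
\bibitem{ABC} A. Auffinger, G. Ben Arous and J. \v Cern\'y, \emph{Random matrices and complexity of spin glasses}, Comm. Pure Appl. Math. 66 (2013).
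\bibitem{AC1} A. Auffinger and W.-K. Chen, \emph{The Parisi formula has a unique minimizer}, Comm. Math. Phys. 335 (2015).
\bibitem{AC2} A. Auffinger and W.-K. Chen, \emph{On properties of Parisi measures}, Probab. Theory Related Fields 161 (2015).
\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.
\bibitem{BCG} D. Belius, F. Concetti and G. Genovese, \emph{On the determinant in Bray--Moore's TAP complexity formula}, arXiv:2401.08529.
\bibitem{BSZ} G. Ben Arous, E. Subag and O. Zeitouni, \emph{Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Biane} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. 46 (1997).
\bibitem{B1} J. Boursier, \emph{The Legendre structure of the TAP complexity for the Ising spin glass}, arXiv:2604.20660.
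\bibitem{B2} J. Boursier, \emph{Large deviations for the maximum of the generalized TAP free energy}, arXiv:2607.29330.
\bibitem{BM} A.~J. Bray and M.~A. Moore, \emph{Metastable states in spin glasses}, J. Phys. C 13 (1980).
\bibitem{CGPM} A. Cavagna, I. Giardina, G. Parisi and M. M\'ezard, \emph{On the formal equivalence of the TAP and thermodynamic methods in the SK model}, J. Phys. A 36 (2003).
\bibitem{Chen} W.-K. Chen, \emph{Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound}, Ann. Probab. 45 (2017).
\bibitem{CPS} W.-K. Chen, D. Panchenko and E. Subag, \emph{Generalized TAP free energy}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CLR} A. Crisanti, L. Leuzzi and T. Rizzo, \emph{Complexity in mean-field spin-glass models: Ising $p$-spin}, Phys. Rev. B 71 (2005).
\bibitem{FMM} Z. Fan, S. Mei and A. Montanari, \emph{TAP free energy, spin glasses and variational inference}, Ann. Probab. 49 (2021).
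\bibitem{FP} S. Franz and G. Parisi, \emph{Recipes for metastable states in spin glasses}, J. Physique I 5 (1995).
\bibitem{Fyodorov} Y.~V. Fyodorov, \emph{High-dimensional random fields and random matrix theory}, Markov Process. Related Fields 21 (2015).
\bibitem{HS} B. Huang and M. Sellke, \emph{A constructive proof of the spherical Parisi formula}, arXiv:2311.15495.
\bibitem{HS2} B. Huang and M. Sellke, \emph{Strong topological trivialization of multi-species spherical spin glasses}, arXiv:2308.09677.
\bibitem{KK} J. Kent-Dobias and J. Kurchan, \emph{How to count in hierarchical landscapes: a full solution to mean-field complexity}, Phys. Rev. E 107 (2023).
\bibitem{Ledoux} M. Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.
\bibitem{MW} B. McKenna and Q. Wu, \emph{A simple approach to the complexity of mean field Ising spin glasses}, arXiv:2611.08374.
\bibitem{Monasson} R. Monasson, \emph{Structural glass transition and the entropy of the metastable states}, Phys. Rev. Lett. 75 (1995).
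\bibitem{MR} A. Montanari and F. Ricci-Tersenghi, \emph{On the nature of the low-temperature phase in discontinuous mean-field spin glasses}, Eur. Phys. J. B 33 (2003).
\bibitem{Panchenko} D. Panchenko, \emph{The Sherrington--Kirkpatrick model}, Springer, 2013.
\bibitem{Pastur} L.~A. Pastur, \emph{On the spectrum of random matrices}, Theoret. and Math. Phys. 10 (1972).
\bibitem{Pei} Y.~R. Pei, \emph{TAP states at upper deviations of the free energy: existence, localization and marginal stability in Ising spin glasses}, arXiv:2610.06490.
\bibitem{Rieger} H. Rieger, \emph{The number of solutions of the Thouless--Anderson--Palmer equations for $p$-spin-interaction spin glasses}, Phys. Rev. B 46 (1992).
\bibitem{Subag} E. Subag, \emph{The complexity of spherical $p$-spin models---a second moment approach}, Ann. Probab. 45 (2017).
\bibitem{TalParisi} M. Talagrand, \emph{The Parisi formula}, Ann. of Math. 163 (2006).
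\bibitem{TalLD} M. Talagrand, \emph{Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis}, J. Stat. Phys. 126 (2007).
\end{thebibliography}

\end{document}
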